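\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\RR{\mathbb R}
\def\Sp{\mathbb S^{d-1}}
\def\cH{\mathcal H}
\def\cM{\mathcal M}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cV{\mathcal V}
\def\cD{\mathcal D}
\def\cI{\mathcal I}
\def\bc{\mathbf c}
\def\fn{\mathfrak n}
\def\ii{\mathrm i}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Non-uniqueness for fractional Fokker--Planck]{Non-uniqueness in the inverse problem for fractional Fokker--Planck}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether the albedo operator of the stationary fractional Fokker--Planck equation, the highly forward-peaked limit of radiative transfer, determines the diffusion and absorption coefficients. We show that it does not, in any dimension $d\geq2$ and for any order $s\in(0,1)$. The counterexamples are isotropic, $C^\infty$, and arbitrarily close to a homogeneous medium. Moreover, any two objects can be made exactly indistinguishable by smooth, nondegenerate coatings.
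\end{abstract}
\maketitle

\section{Introduction}

Optical tomography seeks the absorption and scattering properties of a medium from the light that crosses its boundary. At equilibrium, the density $u(x,\theta)$ of photons at $x\in\RR^d$ with direction $\theta\in\Sp$ solves the radiative transfer equation
\begin{equation}\label{RTE}
\theta\cdot\nabla_xu+\lambda(x)u=\int_{\Sp}k(x,\theta,\theta')\big(u(x,\theta')-u(x,\theta)\big)d\theta'+f .
\end{equation}
All boundary experiments are encoded in the \emph{albedo operator}, which maps incoming to outgoing radiation. For integrable kernels and $d\geq3$, Choulli and Stefanov \cite{CS} proved that this operator determines $\lambda$ and $k$. Their proof, and much of the theory surveyed in \cite{B}, isolates the photons that have scattered at most once.

In tissues and turbulent atmospheres, scattering is very frequent and highly forward-peaked. For kernels of Henyey--Greenstein type, \eqref{RTE} then converges to a fractional Fokker--Planck equation \cite{AS,BP2}. The limit is hypoelliptic \cite{AS,GPR}, and the singularities used in \cite{CS} disappear. The resulting degradation of the linearized inverse problem is studied in \cite{CLW}. Bal and Palacios \cite{BP1,BP2} showed that narrow beams are approximated by Fermi pencil-beams when the diffusion is small, and they used this model for reconstructions in \cite{BP3}. They point out in \cite[\S1]{BP3} that the recovery of the coefficients of the Fokker--Planck equations themselves from boundary measurements is an open problem.

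We settle the uniqueness question for the stationary fractional equation. The answer is negative, even for smooth and nearly constant coefficients.

This is in contrast with \eqref{RTE}, and also with the Calder\'on problem, in which a smooth isotropic conductivity is uniquely determined \cite{SU}. The closest counterexamples with full data that we know of concern the Calder\'on problem. They use conductivities that are degenerate \cite{GLU}, or of low regularity \cite{OAI,CJLT}, or anisotropic at a nonzero frequency \cite{DHKN}; see also \cite{DEHKN}.

\subsection{Fractional Fokker--Planck equation}
Fix $d\geq2$ and $s\in(0,1)$. On $Q=\RR^d\times\Sp$ we consider
\begin{equation}\label{FP}
Pu:=\theta\cdot\nabla_xu+\sigma(x)Lu+\lambda(x)u=f,
\end{equation}
where
\[
Lu(\theta):=\mathrm{p.v.}\int_{\Sp}K(\theta,\theta')\big(u(\theta)-u(\theta')\big)d\theta',\qquad K(\theta,\theta'):=(1-\theta\cdot\theta')^{-\frac{d-1}2-s}.
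\]
This is the equation of \cite{BP2}, with the constants absorbed in $\sigma$. The classical Henyey--Greenstein kernel leads to $d=3$ and $s=1/2$.

A \emph{medium} is a pair $(\sigma,\lambda)$ of bounded measurable functions with positive lower bounds, and we identify it with $P$. We fix a homogeneous medium $P_0$ with arbitrary constant coefficients $\sigma_0,\lambda_0>0$, and a number $0<\nu\leq\frac12\min\{\sigma_0,\lambda_0\}$. We write $\cM_R$ for the set of media with $\sigma,\lambda\geq\nu$ that agree with $P_0$ outside the ball $B_R=B(0,R)$.

A \emph{coating} is a perturbation $W=q(x)L+p(x)$ with $p,q\in C_c^\infty(\RR^d)$ and $|p|,|q|\leq\nu$, supported where the medium agrees with $P_0$. We set $\|W\|_{C^m}=\|p\|_{C^m}+\|q\|_{C^m}$.

Let $\cH=L^2(\RR^d;H^s(\Sp))$. For $f\in\cH'$, equation \eqref{FP} has a unique solution $u=Gf\in\cH$. The solution operators of $P_0$, $P'$, $P+W$ and $P'+W$ are denoted by $G_0$, $G'$, $G_W$ and $G'_W$.

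\subsection{Albedo operator}
We say that two media \emph{have the same albedo operator} on a bounded domain $\Omega$ if every source-free solution of either equation in $\Omega\times\Sp$ coincides, near $\partial\Omega$, with a source-free solution of the other. Solutions are understood to be locally in $\cH$. The two solutions then have the same incoming and outgoing traces, however these are defined.

For $P,P'\in\cM_R$, the discrepancy seen from outside $B_R$ is measured by
\[
d_R(P,P'):=\big\|\mathbf 1_{|x|>R}(G'-G)\mathbf 1_{|x|>R}\big\|_{\cH'\to\cH}.
\]
If $d_R(P,P')=0$, the two media have the same albedo operator on every $\Omega\supset\overline{B_R}$. Indeed, let $Pu=0$ in $\Omega$, let $\chi\in C_c^\infty(\Omega)$ equal one near $\overline{B_R}$, and put $f=(\theta\cdot\nabla\chi)u$. Then $\chi u=Gf$. The function $u'=(1-\chi)u+G'f$ solves $P'u'=0$ in $\Omega$ and equals $u$ outside $B_R$.

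\subsection{Main results}
In the three statements below, $0<R<R'$, $m\in\mathbb N$ and $\delta>0$ are arbitrary, and $\mathcal O=\{R<|x|<R'\}$. The first one gives a smooth medium inside which every small object can be hidden.

\begin{theorem}[Non-uniqueness]\label{thm1}
There exist $\varepsilon>0$ and a medium $(\sigma,\lambda)$, with $\sigma-\sigma_0$ and $\lambda-\lambda_0$ in $C_c^\infty(\mathcal O)$ and of $C^m$ norm at most $\delta$, with the following property. Let $\sigma_1,\lambda_1$ be measurable functions that vanish outside $B_R$ and are bounded in modulus by $\varepsilon$. Then there is $\tilde\sigma\in C_c^\infty(\mathcal O)$ with $\|\tilde\sigma\|_{C^m}\leq\delta$ such that
\[
(\sigma,\lambda)\qquad\text{and}\qquad(\sigma+\sigma_1+\tilde\sigma,\ \lambda+\lambda_1)
\]
have the same albedo operator on every $\Omega\supset\overline{B_{R'}}$.
\end{theorem}

Taking $\sigma_1,\lambda_1\in C_c^\infty(B_R)$, we see that neither coefficient is determined within the class of smooth media. The choice $\lambda_1=0$ shows that $\sigma$ is not determined even when $\lambda$ is known. Since $\sigma_0$ is arbitrary, this includes the narrow beam regime of \cite{BP2}.

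The objects need not be small if the surrounding layers are allowed to absorb strongly.

\begin{theorem}[Any two objects]\label{thm2}
Any two media given on $B_R$ have extensions to $\RR^d$ that are smooth in $\{|x|>R\}$, agree with $P_0$ outside $B_{R'}$, and have the same albedo operator on every $\Omega\supset\overline{B_{R'}}$. The extensions are bounded, have positive lower bounds, and have the same absorption in $\{|x|>R\}$.
\end{theorem}

Both results follow from the next one, which turns approximate agreement of measurements into exact agreement.

\begin{theorem}[From approximate to exact agreement]\label{thm3}
There exists $\varepsilon_0>0$ such that every $P\in\cM_R$ admits a coating $W$, supported in $\mathcal O$ and with $\|W\|_{C^m}\leq\delta$, with the following property. For every $P'\in\cM_R$ with $d_R(P,P')\leq\varepsilon_0$, there is $\tilde\sigma\in C_c^\infty(\mathcal O)$ with $\|\tilde\sigma\|_{C^m}\leq\delta$ and
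\[
d_{R'}(P+W,\ P'+W+\tilde\sigma L)=0 .
\]
\end{theorem}

These theorems concern stationary measurements. They do not decide whether $P_0$ itself is determined by its albedo operator, or whether $\lambda$ is determined when $\sigma$ is known. The proof uses the nonlocality of $L$ and does not cover $s=1$.

The mechanism is a comparison of two counts. Up to an error $e^{-\tau}$, a homogeneous layer transmits at most about $\tau^{2(d-1)\max\{1,1/2s\}}$ independent fields. On the other hand, a pencil-beam of length $\ell$ has angular width $\ell^{1/2s}$ and spatial width $\ell^{1+1/2s}$ (see \cite[\S3.2]{BP2}), so a unit surface is crossed by $\ell^{-(d-1)(1+1/s)}$ distinguishable beams. Because
\begin{equation}\label{gap}
2\max\{1,\tfrac1{2s}\}<1+\tfrac1s ,
\end{equation}
the second count is the larger one when $\ell=\tau^{-1+\kappa}$ and $\kappa>0$ is small. A weak microstructure can therefore relay all the transmitted fields, beam by beam, to a single point. Each relay costs a power of $\tau$, and the total loss is only $e^{-o(\tau)}$. A small scatterer at that point then cancels a discrepancy of size $e^{-\tau}$ up to an error $e^{-3\tau/2}$. We repeat this in thinner and thinner shells.

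Several of the tools are borrowed. The use of smoothing to count observable degrees of freedom comes from the theory of instability \cite{Ma,KRS}. The microstructure is selected by a net and small-ball argument, as for rectangular random matrices \cite{RV}. The iteration is a Newton scheme with loss of domain, in the tradition of \cite{Mo}. Absorbing layers, used for Theorem \ref{thm2}, are standard in approximate cloaking \cite{KOVW}.

We write $a\lesssim b$ for $a\leq Cb$. Constants and exponents $C,c>0$ may change from line to line. They never depend on the upper bounds of a medium in $\cM_R$, and they are uniform for $R$ in compact subsets of $(0,\infty)$. Supports refer to the variable $x$ unless stated otherwise. We write $\|u\|_U$ for the norm of $L^2(U\times\Sp)$ and $\|u\|$ for that of $L^2(Q)$. Functions are real, except in Fourier decompositions.

Section \ref{sec2} contains the estimates for the homogeneous equation. In Section \ref{sec3} we build scalar microstructures that act as arbitrary reciprocal scattering kernels. Section \ref{sec4} proves that the transmitted fields can be observed at one point, and Section \ref{sec5} deduces the three theorems.

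\section{Analysis of the fractional Fokker--Planck equation}\label{sec2}

\subsection{Well-posedness and reciprocity}
The operator $L$ is nonnegative and commutes with $O(d)$, and its quadratic form is a multiple of the squared Gagliardo seminorm of $H^s(\Sp)$. On spherical harmonics of degree $l$ it is therefore multiplication by a number comparable to $l^{2s}$.

Existence for \eqref{FP} follows from Lions' lemma, as in \cite[\S2.2]{BP2}. Mollification in $x$ gives $\langle\theta\cdot\nabla_xu,u\rangle=0$ whenever $u\in\cH$ and $\theta\cdot\nabla_xu\in\cH'$. Hence
\begin{equation}\label{energy}
\langle\sigma Lu,u\rangle+\langle\lambda u,u\rangle=\langle f,u\rangle ,
\end{equation}
which yields uniqueness and $\|G\|_{\cH'\to\cH}\lesssim\nu^{-1}$. We also have $G'-G=-G'(P'-P)G$.

If $Pu=0$ near the support of a cutoff $\chi(x)$, then
\begin{equation}\label{cut}
\chi u=G\big((\theta\cdot\nabla\chi)u\big),\qquad\|\chi u\|_{\cH}\lesssim\|\nabla\chi\|_\infty\|u\|_{\supp\nabla\chi}.
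\end{equation}
Finally, $P$ and $G$ are symmetric for the pairing
\[
[u,v]:=\int_Qu(x,\theta)v(x,-\theta)\,dxd\theta .
\]
We refer to this symmetry as \emph{reciprocity}.

\subsection{Regularity of free solutions}
We call $u$ \emph{free} in an open set $U\subset\RR^d$ if $P_0u=0$ in $U\times\Sp$. By \eqref{gap} we can fix, for the rest of the paper, a number $\gamma$ with
\begin{equation}\label{gamma}
\max\{1,\tfrac1{2s}\}<\gamma<\tfrac12(1+\tfrac1s).
\end{equation}
The operator $G_0$ is the Fourier multiplier $\mathcal R(\xi)=(\ii\theta\cdot\xi+\sigma_0L+\lambda_0)^{-1}$. We continue it to complex frequencies by a truncated version of the complex rotations of \cite{Mk}.

\begin{lemma}\label{lem:res}
If $\xi,\zeta\in\RR^d$, $\xi\neq0$ and $|\zeta|\leq c|\xi|$, then $\mathcal R(\xi+\ii\zeta)$ exists on $L^2(\Sp)$ and
\[
\|\mathcal R(\xi+\ii\zeta)\|\lesssim\exp\big(C|\zeta|^{1+1/2s}/|\xi|\big).
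\]
\end{lemma}
\begin{proof}
After a rotation, $\xi=|\xi|e_1$ and $\zeta\in\operatorname{span}(e_1,e_2)$. With $Z=\theta_1+\ii\theta_2$ we have
\[
\theta\cdot(\xi+\ii\zeta)=\beta(e^aZ+e^{-a}\bar Z)
\]
for complex numbers $\beta=|\xi|/2+O(|\zeta|)$ and $a=O(|\zeta|/|\xi|)$. Decompose $L^2(\Sp)$ according to the Fourier mode $n\in\mathbb Z$ of the rotations of this plane. Multiplication by $Z$ raises $n$ by one.

For an integer $N\geq1$, let $S$ multiply the mode $n$ by $\exp(-a\max\{-N,\min\{n,N\}\})$, and let $\Pi$ project on $|n|\geq N$. Both operators commute with $L$, and $L\geq cN^{2s}\Pi$. Moreover,
\[
S\,\theta\cdot(\xi+\ii\zeta)\,S^{-1}=2\beta\theta_1+E,\qquad E=\Pi E\Pi,\quad\|E\|\lesssim|\zeta| .
\]
Take $N=1+\lfloor C|\zeta|^{1/2s}\rfloor$ with $C$ large. Since $\arg\beta$ is small, the real part of
\[
e^{-\ii\arg\beta}\big(2\ii\beta\theta_1+\ii E+\sigma_0L+\lambda_0\big)
\]
is at least $\lambda_0/2$, and the same holds for its adjoint. This operator is therefore invertible. It remains to note that $\|S\|\|S^{-1}\|\leq e^{2|a|N}$.
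\end{proof}

\begin{proposition}\label{prop:gev}
Let $u$ be free in $B=B(x_0,H)$, with $H\leq1$. Then $u$ is smooth in $B\times\Sp$. For all $j\geq0$ and $|\alpha|=j$, with constants independent of $j$,
\begin{align}
|\partial_x^\alpha u(x_0,\theta)|&\lesssim H^{-C}\big(Cj^\gamma H^{-1-1/2s}\big)^{j}\|u\|_B,\label{gevx}\\
|\Delta_\theta^ju(x_0,\theta)|&\lesssim H^{-C}\big(Cj^\gamma H^{-1/2s}\big)^{2j}\|u\|_B.\label{gevt}
\end{align}
\end{proposition}
\begin{proof}
Let $x_0=0$. By \eqref{cut}, at the cost of a factor $H^{-1}$, we may assume that $u=G_0f$, where $\|f\|\leq1$ and $f$ is supported in $H/2\leq|x|\leq H$. Let $\varphi$ be a cutoff of Gevrey order $\gamma$, equal to one on $B_1$ and supported in $B_2$, and let $S_\Xi$ be the multiplier $\varphi(\xi/\Xi)$. For $\Xi\geq\Xi_H:=H^{-1-1/2s}$, put $Y=(\Xi/\Xi_H)^{1/\gamma}$.

\smallskip\noindent\emph{Spatial frequencies.} The operator $\partial_x^\alpha(S_{2\Xi}-S_\Xi)G_0$ is convolution with
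\[
\mathcal K(x)=(2\pi)^{-d}\int e^{\ii x\cdot\xi}(\ii\xi)^\alpha\big(\varphi(\xi/2\Xi)-\varphi(\xi/\Xi)\big)\mathcal R(\xi)\,d\xi .
\]
For $|x|\geq H/4$, integrate by parts $n=\lfloor c_1c_2Y\rfloor$ times in the direction of $x$, where $c_1,c_2$ are small. We estimate the derivatives of $\xi^\alpha\mathcal R(\xi)$ by Cauchy's formula on discs of radius $c_2Y/H\leq c_2\Xi$. On these discs, Lemma \ref{lem:res} and $\gamma>1/2s$ give $\|\mathcal R\|\lesssim\exp(Cc_2^{1+1/2s}Y)$. Each derivative costs at most $C\max\{nH/(c_2Y),\,n^\gamma/\Xi\}\leq Cc_1H$. Thus
\[
\|\mathcal K(x)\|\lesssim(C\Xi)^{j+d}(Cc_1)^n\exp(Cc_2^{1+1/2s}Y).
\]
Choosing first $c_1$ and then $c_2$ small, we obtain
\begin{equation}\label{block}
\|\partial_x^\alpha(S_{2\Xi}-S_\Xi)u(x,\cdot)\|_{L^2(\Sp)}\lesssim(C\Xi)^{j+d}e^{-cY},\qquad|x|\leq H/4 .
\end{equation}
Sum over dyadic $\Xi$ and use Bernstein's inequality for $S_{\Xi_H}u$. This gives \eqref{gevx} on $B_{H/4}$, with the $L^2(\Sp)$ norm on the left.

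\smallskip\noindent\emph{Angular frequencies.} Let $\Pi_N$ project on spherical harmonics of degree at least $N$. Take an integer $N\geq H^{-1/2s}$ and $\Xi=N/H$, so that $Y\leq\min\{N^{1/\gamma},HN^{2s}\}$. With $t_0=H/4$, write
\[
u=(1-S_\Xi)u+S_\Xi\int_0^{t_0}e^{-tP_0}f\,dt+S_\Xi e^{-t_0P_0}u .
\]
At $x=0$, the first term is $O(\Xi^Ce^{-cY})$ by \eqref{block}. So is the second: the integral vanishes in $B_{H/4}$ by finite speed of propagation, and the kernel of $S_\Xi$ is $O(\Xi^d\exp(-c|\Xi x|^{1/\gamma}))$.

For the third term, fix $|\xi|\leq2\Xi$ and consider $\partial_tw+(\ii\theta\cdot\xi+\sigma_0L+\lambda_0)w=0$ on $[0,t_0]$. Multiply the component of degree $l$ by
\[
\exp\big(a(t/t_0)\min\{(l-N)_+,N\}\big),\qquad a=c_3\min\{HN^{2s-1},1\}.
\]
Multiplication by $\theta\cdot\xi$ changes the degree by one. The weight therefore adds to the equation an operator $E=\Pi_NE\Pi_N$ with $\|E\|\lesssim aN/H\leq c_3N^{2s}$. For small $c_3$ this is absorbed by $\sigma_0L$, so the weighted norm does not increase. Hence $\|\Pi_{2N}w(t_0)\|\leq e^{-aN}\|w(0)\|$, and $aN\geq c_3Y$. Altogether,
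\[
\|\Pi_{2N}u(0,\cdot)\|_{L^2(\Sp)}\lesssim(N/H)^C\exp\big(-c(NH^{1/2s})^{1/\gamma}\big).
\]
Dyadic summation and Sobolev embedding give \eqref{gevt}. The derivatives $\partial_x^\alpha u$ are again free. Applying \eqref{gevt} to them yields smoothness and the pointwise form of \eqref{gevx}.
\end{proof}

We shall often use two consequences. If $u$ is free in $B(x_0,H)$, then
\begin{equation}\label{int}
\|u\|_{C^k(B(x_0,H/2)\times\Sp)}\lesssim_kH^{-C(k+1)}\|u\|_{B(x_0,H)} .
\end{equation}
If $f\in L^1\cap L^2$ vanishes in $B(x_0,2H)$, then
\begin{equation}\label{L1}
\|G_0f\|_{C^k(B(x_0,H/2)\times\Sp)}\lesssim_kH^{-C(k+1)}\|f\|_{L^1}.
\end{equation}
To see the latter, let $g$ be supported in $B(x_0,H)$. By \eqref{int}, $|G_0g|\lesssim H^{-C}\|g\|$ on $\supp f$. Reciprocity gives $\|G_0f\|_{B(x_0,H)}\lesssim H^{-C}\|f\|_{L^1}$, and we apply \eqref{int} again.

\subsection{Ballistic approximation}
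Over short distances, $G_0$ is close to
\[
Tf(x,\theta):=\int_0^\infty f(x-t\theta,\theta)\,dt .
\]
Given a closed ball $B$ of radius $\ell$ and $\alpha\leq1/4$, an \emph{$\alpha$-path} from $(x,\theta)\in B\times\Sp$ is a curve $(X_t,\Theta_t)$, $0\leq t\leq4\ell$, with $|\Theta_t-\theta|\leq\alpha$ and $X_t=x-\int_0^t\Theta_{t'}dt'$.

\begin{lemma}\label{lem:bal}
Let $f$ be continuous and supported in $B$, and let $\ell\alpha^{-2s}$ be sufficiently small. Suppose that the integral of $|f|$ along every $\alpha$-path is at most $S$. Then, for $x\in B$,
\[
|G_0f(x,\theta)-Tf(x,\theta)|\leq\sup\Big|\int_0^{4\ell}f(X_t,\Theta_t)dt-Tf(x,\theta)\Big|+CS(\ell\alpha^{-2s}+\ell^c),
\]
where the supremum is over the $\alpha$-paths from $(x,\theta)$.
\end{lemma}
\begin{proof}
Let $\Theta_t$ be the Feller process generated by $-\sigma_0L$ and started at $\theta$. Then
\[
G_0f(x,\theta)=\mathbb E\int_0^\infty e^{-\lambda_0t}f(X_t,\Theta_t)dt .
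\]
Dynkin's formula, applied to a cutoff at scale $\alpha$, shows that $\Theta$ leaves the cap $|\Theta-\theta|\leq\alpha$ before time $t$ with probability $O(t\alpha^{-2s})$.

Integration along lines gives $\|f\|_{L^1}\lesssim S\ell^{d-1}$. If $H=\ell^c$ with $c$ small, \eqref{L1} then shows that $G_0|f|\lesssim HS$ at distance at least $H$ from the center of $B$.

Let $V=\sup G_0|f|$. By the strong Markov property, it suffices to take this supremum over $x\in B$. For such $x$, stop the process at the first of the following times: a deviation of $\Theta$ by more than $\alpha$ during $[0,4\ell]$, a deviation by more than $1/4$, and the time $2H$. The first two events have total probability $O(\ell\alpha^{-2s}+H)$. The stopped path is outside $B$ after time $4\ell$. In the third case, it ends at distance at least $H$ from the center of $B$. Consequently
\[
V\leq S+C(\ell\alpha^{-2s}+H)V+CHS,
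\]
and so $V\lesssim S$. The same decomposition, applied to $f$, proves the lemma.
\end{proof}

\begin{corollary}\label{cor:bal}
Let $F$ be smooth and supported in $B_5$, and let $f(x,\theta)=F((x-x_0)/r,\theta)$ with $r$ small. Then
\[
\|(G_0f)(x_0+r\,\cdot,\cdot)-rTF\|_{C^k(B_5\times\Sp)}\lesssim_kr^{1+c}\|F\|_{C^{k+1}} .
\]
\end{corollary}
\begin{proof}
For $k=0$, use Lemma \ref{lem:bal} with $\alpha=r^{1/4}$. The fields $r\partial_{x_i}$, and the generators of simultaneous rotations of $x-x_0$ and $\theta$, commute with $G_0$ and $T$. After rescaling, they span the tangent spaces of $\overline{B_5}\times\Sp$. This gives the general case.
\end{proof}

\section{Synthesis of scattering kernels}\label{sec3}

A perturbation $q(x)L$ acts on two solutions through $[qLu,u']$, which involves an average over directions. We now show that, in the presence of a weak absorbing microstructure, scalar functions $q$ can select any pair of directions. Two small absorbers cast narrow shadows on a point, and a scatterer at that point couples the two shadows through the kernel $K$. To remove the larger terms of lower order, we repeat this device along a line with oscillating amplitudes.

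\begin{proposition}\label{prop:syn}
There is $C_0$, and for each $m$ an exponent $A_m$, such that the following holds for every compact subset $U$ of a fixed ball and every sufficiently small $\eta>0$. There are a $C\eta$-dense set $\cI$ of at most $\eta^{-C_0}$ triples $\iota=(x_\iota,\theta_{\iota,1},\theta_{\iota,2})\in U\times\Sp\times\Sp$, and smooth functions $p(x)$ and $q_\iota(x)$, with
\[
\supp q_\iota\subset B(x_\iota,2\eta),\quad\supp p\subset\bigcup_\iota B(x_\iota,2\eta),\quad\|p\|_{C^m}\leq\eta^2,\quad\|q_\iota\|_{C^m}\leq\eta^{-A_m}.
\]
They have the following property. Let $\eta^{1/C_0}\leq\varrho\leq1$, $B=B(x_0,8\varrho)$ and $\|q\|_\infty\leq\eta^{A_m}$. To each solution of $(P_0+qL+p)u=0$ in $B$ there corresponds a function $u^\flat$, free in $B(x_0,4\varrho)$, with
\begin{equation}\label{flat}
\|u-u^\flat\|_{B}\leq\eta\|u\|_B .
\end{equation}
For any two such solutions $u,u'$ and any $\iota$ with $x_\iota\in B(x_0,2\varrho)$,
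\begin{equation}\label{syn}
\big|[q_\iota Lu,u']-u^\flat(x_\iota,\theta_{\iota,1})u'^\flat(x_\iota,\theta_{\iota,2})-u^\flat(x_\iota,\theta_{\iota,2})u'^\flat(x_\iota,\theta_{\iota,1})\big|\leq\eta^{1/2}\|u\|_B\|u'\|_B .
\end{equation}
\end{proposition}
\begin{proof}
\emph{Construction.} Take $\eta$-nets of $U$ and $\Sp$, and let $\cI$ consist of the triples of net points with $|\theta_{\iota,1}\pm\theta_{\iota,2}|\geq10\eta$ for both signs. Number the pairs $(\iota,j)\in\cI\times\{1,2\}$ by $i=1,\dots,n$, and give them the frequencies
\[
\omega_{\iota,j}=\frac12+\frac{i+3ni^2}{100n^3}\in[0.5,0.54].
\]
A sum of two of these determines the unordered pair of indices. Put $\omega_\iota=\omega_{\iota,1}+\omega_{\iota,2}$, and add to $\omega_\iota$ at most two frequencies with arbitrary signs. The result has modulus in $[(100n^3)^{-1},3]$, unless we have added exactly $-\omega_{\iota,1}$ and $-\omega_{\iota,2}$.

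Let $\Phi_0\geq0$ be a bump of integral one at scale $\eta$, supported in $B_\eta$. Let $\beta_{\iota,j}\geq0$ be a similar bump on the sphere, supported within $\eta$ of $\theta_{\iota,j}$. Fix $0\leq\rho\in C_c^\infty(1,2)$ of integral one, and set
\[
\Phi_{\iota,j}(X)=\rho(|X|)\,\beta_{\iota,j}(-X/|X|).
\]
For $|X|\leq\eta$, the shadow $T\Phi_{\iota,j}(X,\cdot)$ is nonnegative and supported within $3\eta$ of $\theta_{\iota,j}$. Its integral over the sphere is $\int\Phi_{\iota,j}(X')|X-X'|^{1-d}dX'=1+O(\eta)$.

Let $k_0=\lceil100n^3/\eta\rceil$, $b=\eta/k_0$ and $x_{\iota,k}=x_\iota+kbe_1$ for $k\in\mathbb Z$. Let $a_k=a(k/k_0)$, where $0\leq a\in C_c^\infty(-1,1)$ and $a(0)=1$. Finally let $r=\eta^A$, with $A$ large and independent of $m$, and let $\delta_*=r^{m+d+3}\eta^m$. We define
\[
p=\delta_*\sum_{\iota,j,k}a_k\cos(k\omega_{\iota,j})\,\Phi_{\iota,j}\Big(\frac{x-x_{\iota,k}}r\Big),\qquad
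q^0_\iota=\sum_ka_k\cos(k\omega_\iota)\,\Phi_0\Big(\frac{x-x_{\iota,k}}r\Big).
\]
Below, exponents $C$ do not depend on $A$. We have $\|p\|_\infty\lesssim\delta_*\eta^{-C}$, and $\|p\|_{C^m}\leq\eta^2$ for large $A$. The function $q_\iota$ will be a multiple of $q_\iota^0$. We take $A_m$ so large that $\|q\|_\infty\leq\delta_*^3$, and we normalize $\|u\|_B=\|u'\|_B=1$.

\smallskip\noindent\emph{Born expansion.} For $0\leq i\leq3$, let $\chi_i$ equal one on $B(x_0,(3+i)\varrho)$ and be supported in $B(x_0,(3.5+i)\varrho)$. For $i\geq1$, set
\[
v_i=u+G_0\big(\chi_i(qL+p)u\big),\qquad u^\flat=v_1 .
\]
Then $v_i$ is free in $B(x_0,(3+i)\varrho)$. By \eqref{cut},
\[
\|v_i-u\|_\cH\lesssim\varrho^{-1}(\|p\|_\infty+\|q\|_\infty),
\]
which gives \eqref{flat}. Substituting these identities into one another, we find on $B(x_0,3\varrho)$
\[
u=\chi_0v_1-G_0(p\chi_1v_2)+G_0\big(p\chi_1G_0(p\chi_2v_3)\big)+O_\cH(\delta_*^3\eta^{-C}).
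\]
Insert this expansion, and the one for $u'$, into $[q^0_\iota Lu,u']$. We call a quantity negligible if it is $O(\eta\delta_*^2r^{d+2})$. For large $A$, the remainders and all terms of degree at least three in $p$ are negligible.

\smallskip\noindent\emph{Nonresonant terms.} Let $\mathsf S$ be the shift $x\mapsto x+be_1$, acting on functions. We say that $w$, in $\cH$, $L^\infty$ or $L^1$, has frequency $\omega$ if
\[
\|(e^{-\ii\omega}\mathsf S-1)^jw\|\lesssim_j\eta^{-C}k_0^{-j}\qquad\text{for all }j\geq0,
\]
with $C$ independent of $j$. By the discrete Leibniz rule, frequencies add under products and under pairing in $\theta$. The operators $G_0$ and $L$ commute with $\mathsf S$.

By \eqref{int}, the functions $\chi_{i-1}v_i$ and $\chi_i$ have frequency zero if $C_0$ is large. Writing the cosines as exponentials splits $p/\delta_*$ and $q_\iota^0$ into pieces with frequencies $\pm\omega_{\iota',j}$ and $\pm\omega_\iota$. Each of the $O(\eta^{-C})$ resulting terms is a power of $\delta_*$ times the integral of a function $w\in L^1(\RR^d)$ with some frequency $\omega$. If $\omega\neq0$, then
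\[
\Big|\int w\,dx\Big|=|e^{-\ii\omega}-1|^{-j}\Big|\int(e^{-\ii\omega}\mathsf S-1)^jw\,dx\Big|\lesssim_j\eta^{j-C},
\]
which is negligible for large $j$.

\smallskip\noindent\emph{Resonant terms.} The remaining terms contain each of the two arrays $(\iota,1)$ and $(\iota,2)$ exactly once. All the cutoffs equal one on these arrays. By \eqref{int}, we may replace $v_2$ and $v_3$ there by $u^\flat$ with a negligible error, and likewise for $u'$.

Each such term is a sum over three sites $x_{\iota,k}$, one for each array, and contains $G_0$ twice. Measure $C^j$ norms in the variables $((x-x_{\iota,k})/r,\theta)$. By Corollary \ref{cor:bal}, $G_0$ acts from a site to itself as $rT+O(r^{1+c})$, with the loss of one derivative. By \eqref{L1}, it acts between different sites with norm $O(r^db^{-C})=O(r^2\eta^{-C})$. Also, $L$ is bounded from $C^2$ to $C^0$. For large $A$ we may therefore keep only coinciding sites and replace $G_0$ by $rT$.

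On $\supp\Phi_0$, the terms $T(\Phi_{\iota,1}T(\Phi_{\iota,2}\,\cdot))$ and $T(\Phi_{\iota,2}T(\Phi_{\iota,1}\,\cdot))$ vanish, because no backward ray meets both absorbers. We are left with the terms in which $u$ carries one shadow and $u'$ the other. Since $|\theta_{\iota,1}+\theta_{\iota,2}|\geq10\eta$, the operator $L$ couples them through its off-diagonal kernel $-K$. Put
\[
K_\iota=\iiint\Phi_0(X)K(\theta,-\theta')\,T\Phi_{\iota,1}(X,\theta)\,T\Phi_{\iota,2}(X,\theta')\,d\theta d\theta'dX\gtrsim1 .
\]
The integrand is nonnegative, and $u^\flat$ and $u'^\flat$ have Lipschitz constants $O(\varrho^{-C})$. Hence
\[
[q_\iota^0Lu,u']=-\tfrac14\delta_*^2r^{d+2}K_\iota\Big(\sum_ka_k^3\Big)\big(\Sigma+O(\eta\varrho^{-C})\big),
\]
where $\Sigma$ is the sum of the two products in \eqref{syn}. We define $q_\iota$ by dividing $q_\iota^0$ by the prefactor, and we increase $C_0$ and $A_m$ if necessary.
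\end{proof}

\section{Observability via chains of pencil-beams}\label{sec4}

In this section $P\in\cM_R$ and $m$ are fixed, and $\tau$ is large. Constants may depend on $m$, but not on $P$ or $\tau$. We set
\[
h=(\log\tau)^{-2},\qquad R_j=R+jh,\qquad\cA=\{R_2<|x|<R_8\},\qquad J=\tau^\kappa ,
\]
and we let $M$ be the power of two in $[\tau^{1-\kappa},2\tau^{1-\kappa})$. By \eqref{gamma}, we can fix $\kappa>0$ so small that $J^5\leq M$, $J^{3+1/2s}\leq M^{1/2s}$, and
\begin{equation}\label{kappa}
\tau^{2(d-1)(\gamma+\kappa)}J^{C_1}M^{-(d-1)(1+1/s)}\leq\tau^{-\kappa},\qquad C_1:=5d+(d-1)(4+\tfrac1s).
\end{equation}
We also use two lengths $\ell_1\ll\ell_0$. Both are fixed negative powers of $\tau$, and $\ell_1$ is rounded to a power of two. The smallness required of $\ell_0$, and then of $\ell_1$, is specified in the proofs below. It does not depend on the coating.

Let $y=(R_2-\ell_0)e_d$, and let $\mathcal X$ be the space of sources $f\in\cH'$ that vanish in $B_{R_{10}}$. Our goal is the following estimate.

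\begin{theorem}[Observability at one point]\label{thm:obs}
For large $\tau$ there is a coating $W$, supported within $\ell_0/2$ of $\cA$ and with $\|W\|_{C^m}\leq\tau^{-2}$, such that
\[
\|G_Wf\|_{B_{R_4}}\leq\exp(3\tau^{1-\kappa/2})\sup_\theta|G_Wf(y,\theta)|
\]
for every $f\in\mathcal X$ with $\|G_Wf\|_{B_{R_4}}\geq e^{-2\tau}\|f\|_{\cH'}$.
\end{theorem}

\subsection{The number of transmitted fields}

\begin{lemma}\label{lem:dim}
There is a space $\cV\subset L^2(Q)$ of functions supported in $\{R_9\leq|x|\leq R_{10}\}$, of dimension $D\lesssim\tau^{2(d-1)(\gamma+\kappa)}$, with the following property. For every coating $W$ supported in $B_{R_8+h/2}$, there is a linear map $\mathcal X\ni f\mapsto\phi\in\cV$ such that
\[
\|G_Wf-G_W\phi\|_{B_{R_9}}\leq e^{-4\tau}\|f\|_{\cH'},\qquad\|G_W\phi\|\lesssim\|f\|_{\cH'} .
\]
\end{lemma}
\begin{proof}
Let $\|f\|_{\cH'}=1$. The function $u=G_Wf$ is free within $h/2$ of the sphere $|x|=R_9$. Consider $U(\omega,\theta)=u(R_9\omega,\theta)$ on $\Sp\times\Sp$. The operator $\Delta_\omega$ is a sum of squares of rotation fields, so the coefficients of the derivatives of order $n$ in $\Delta_\omega^j$ have total size at most $C^jj^{2j-n}$. Proposition \ref{prop:gev} thus bounds both $\Delta_\omega^jU$ and $\Delta_\theta^jU$ by $h^{-C}(Ch^{-C}j^\gamma)^{2j}$.

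Let $U_N$ be the projection of $U$ on harmonics of degree at most $N=\tau^{\gamma+\kappa}$ in each variable. Taking $j=\lceil\tau\rceil$ gives $\|U-U_N\|_{L^2}\leq e^{-10\tau}$.

Let $\chi$ be a radial cutoff that drops from one to zero between $R_9$ and $R_9+b$, where $b=e^{-10\tau}$. Put $\phi=(\theta\cdot\nabla\chi)U_N(x/|x|,\theta)$. These functions lie in a fixed space of dimension $O(N^{2(d-1)})$, and
\[
\|(\theta\cdot\nabla\chi)u-\phi\|\lesssim b^{1/2}h^{-C}+b^{-1/2}e^{-10\tau}.
\]
We conclude by \eqref{cut}.
\end{proof}

\subsection{Choice of the coating}
A \emph{detector} is a function $g\in L^2(Q)$, and its reading of $u$ is $[u,g]$. By reciprocity, it is sensitive to the places where $Gg$ is not small. Suppose that $2D$ detectors are independently sensitive to places where $u$ has size $a$. We show that, for a suitable coating, a field with only $D$ degrees of freedom cannot make all their readings much smaller than $a$. For $\bc=(c_i)\in\RR^{2D}$ we write $g_\bc=\sum c_ig_i$.

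\begin{lemma}\label{lem:rand}
Let $A\geq1$, and let $\cD$ be a set of at most $\tau^A$ detectors of norm at most $\tau^A$. There is an exponent $C_A$ such that, for large $\tau$, some coating $W$, supported within $\tau^{-2A}$ of $\cA$ and with $\|W\|_{C^m}\leq\tau^{-2}$, has the following property.

Let $u\in G_W\cV$ with $\|u\|\leq1$, let $a\geq e^{-6\tau}$, and let $g_1,\dots,g_{2D}\in\cD$. Suppose that for each $\bc$ with $|\bc|_\infty=1$ there is a ball $E\subset\cA$, at distance at least $\tau^{-A}$ from $\partial\cA$ and from the supports of the $g_i$, such that
\begin{equation}\label{test}
\|u\|_E\geq a,\qquad\sup_\theta|Gg_\bc(x,\theta)|\geq\tau^{-A}\quad\text{for all }x\in E .
\end{equation}
Then $\max_i|[u,g_i]|\geq\tau^{-C_A}a$.
\end{lemma}
\begin{proof}
We choose four negative powers of $\tau$, namely $\varrho,\eta,\zeta,\mu$, in this order, each sufficiently small in terms of the previous ones.

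The function $Gg_\bc$ is free within $\tau^{-A}$ of $E$. By \eqref{int}, we can fix $\varrho\leq\tau^{-A-3}$ so that \eqref{test} implies
\begin{equation}\label{test2}
\sup_\theta|Gg_\bc(x,\theta)|\geq\tfrac12\tau^{-A}\qquad\text{whenever }\operatorname{dist}(x,E)\leq\tau^2\varrho .
\end{equation}
Apply Proposition \ref{prop:syn} with $U=\overline\cA$. For $z\in\RR^\cI$ with $|z|_\infty\leq2\zeta$, put
\[
W_z=p+\sum_\iota z_\iota q_\iota L,\qquad G_z=G_{W_z}.
\]
These coatings have the required size and support. We look for $z$ in the cube $\mathcal C=[-\zeta,\zeta]^\cI$. Write $k=2D$ and $\|u\|_\iota=\|\mathbf 1_{B(x_\iota,2\eta)}u\|_\cH$. Below, exponents $C$ do not depend on $\zeta$ or $\mu$.

\smallskip\noindent\emph{Step 1: the readings depend nondegenerately on $z$.} Suppose that $u\in G_z\cV$, $a$ and the $g_i$ satisfy the hypotheses. Let $b$ be the largest power of two not exceeding $\varrho^da$. Let $\nu_\iota$ be the smallest power of two with $\nu_\iota\geq\max\{b,\|u\|_\iota\}$. Then $e^{-7\tau}\leq b\leq\nu_\iota\leq\tau^C$. We claim that the matrix
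\begin{equation}\label{matrix}
\mathsf M_{i\iota}=\nu_\iota^{-1}[q_\iota Lu,G_zg_i]
\end{equation}
satisfies $|\mathsf M^T\bc|_\infty\geq\tau^{-C}|\bc|_\infty$ for all $\bc$.

Let $|\bc|_\infty=1$ and $n(x)=\|u\|_{B(x,\varrho)}$. Some point of $E$ has $n\geq b$. Starting there, move by at most $8\varrho$ whenever this doubles $n$. Since $n\leq1$, we stop after $O(\tau)$ moves, at a point $x_0$ with
\[
n(x_0)\geq b,\qquad\|u\|_{B(x_0,8\varrho)}\lesssim n(x_0).
\]
Apply Proposition \ref{prop:syn} in $B(x_0,8\varrho)$ to $u$ and $u'=G_zg_\bc$. By \eqref{flat}, there is $x_1\in B(x_0,\varrho)$ with $\sup|u^\flat(x_1,\cdot)|\geq n(x_0)$. The function $u'^\flat-Gg_\bc$ is free in $B(x_0,4\varrho)$ and has norm $O(\eta D\tau^A)$ there. For small $\eta$, \eqref{int} and \eqref{test2} thus give $\sup|u'^\flat(x_1,\cdot)|\geq\frac14\tau^{-A}$.

Any two continuous functions $v,v'$ on the sphere satisfy
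\[
\max_{\theta_1,\theta_2}|v(\theta_1)v'(\theta_2)+v(\theta_2)v'(\theta_1)|\geq\tfrac12\|v\|_\infty\|v'\|_\infty .
\]
Indeed, let $\theta_1$ maximize $|v|$. Take $\theta_2=\theta_1$ if $|v'(\theta_1)|\geq\frac12\|v'\|_\infty$, and otherwise let $\theta_2$ maximize $|v'|$. By \eqref{int}, \eqref{syn} and the density of $\cI$, some $\iota$ with $x_\iota\in B(x_0,2\varrho)$ therefore satisfies $|[q_\iota Lu,u']|\gtrsim\tau^{-A}n(x_0)$. Since $\nu_\iota\lesssim\varrho^{-1}n(x_0)$ by \eqref{cut}, the claim follows.

Choose columns $\iota_1,\dots,\iota_k$ of $\mathsf M$ whose determinant has maximal modulus. By Cramer's rule, every other column is a combination of these with coefficients in $[-1,1]$. The square submatrix thus has an inverse of norm at most $\tau^{C_2}$, for a fixed exponent $C_2$.

\smallskip\noindent\emph{Step 2: small readings occur for few $z$.} Call the list $(b,(g_i),(\iota_j),(\nu_{\iota_j}))$ a \emph{type}. There are at most $\tau^{CD}$ types. For a given type, let $Z$ be the set of $z\in\mathcal C$ for which there is $\phi\in\cV$ such that $u=G_z\phi$ satisfies
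\[
\|u\|_{\iota_j}\leq\nu_{\iota_j},\qquad|[u,g_i]|\leq\mu b\qquad(1\leq i,j\leq k),
\]
and the square matrix \eqref{matrix} has an inverse of norm at most $\tau^{C_2}$. This set is $\sigma$-compact. By Step 1, any $z\in\mathcal C$ that belongs to none of the sets $Z$ proves the lemma.

Fix a type and a point $z$ with $|z|_\infty\leq2\zeta$. For $t\in[-\zeta,\zeta]^k$, put
\[
z(t)=z+\sum_jt_j\frac b{\nu_{\iota_j}}e_{\iota_j},\qquad\|u\|_*=\max_j\frac{\|u\|_{\iota_j}}{\nu_{\iota_j}}+\max_i\frac{|[u,g_i]|}b .
\]
We consider only $t=0$ and those $t$ for which $z(t)\in Z$. The resolvent identity reads
\begin{equation}\label{resid}
G_{z(t')}\phi-G_{z(t)}\phi=-\sum_j(t'_j-t_j)\frac b{\nu_{\iota_j}}G_{z(t')}q_{\iota_j}LG_{z(t)}\phi .
\end{equation}
The right side has $\cH$ norm at most $\tau^C\zeta b\|G_{z(t)}\phi\|_*$, while $\|\cdot\|_*\leq\tau^Cb^{-1}\|\cdot\|_\cH$. For small $\zeta$, the seminorms $\phi\mapsto\|G_{z(t)}\phi\|_*$ on $\cV$ are therefore all within a factor two of one another.

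If $z(t)\in Z$, let $\phi_t$ be a corresponding element of $\cV$. Then $\|G_z\phi_t\|_*\leq4$. Suppose that also $z(t')\in Z$ and $\|G_z(\phi_t-\phi_{t'})\|_*\leq\mu$. Then $|[G_{z(t')}\phi_t,g_i]|\leq3\mu b$. By \eqref{resid} and reciprocity,
\[
\Big|\sum_j(t_j'-t_j)\nu_{\iota_j}^{-1}[q_{\iota_j}LG_{z(t)}\phi_t,G_{z(t')}g_i]\Big|\leq4\mu\qquad(1\leq i\leq k).
\]
The matrix here differs by $O(\tau^C\zeta)$ from the invertible matrix attached to $z(t)$ and $\phi_t$. For small $\zeta$ we conclude that $|t-t'|_\infty\leq\tau^{C_3}\mu$.

Now restrict $t$ to the lattice of mesh $2\tau^{C_3}\mu$. The elements $\phi_t$ are then $\mu$-separated in a ball of radius four of a seminormed space of dimension $D$. Hence $z(t)\in Z$ for at most $(C/\mu)^D$ lattice points $t$. In other words, the corresponding translates of $Z$ cover each point at most $(C/\mu)^D$ times. They all lie in a box of volume $2^k|\mathcal C|$. Since $k=2D$,
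\[
\frac{|Z|}{|\mathcal C|}\leq2^k\Big(\frac C\mu\Big)^D\Big(\frac{2\tau^{C_3}\mu}\zeta\Big)^k\leq(\tau^C\zeta^{-2}\mu)^D .
\]
For small $\mu$, the sum of these ratios over all types is less than one.
\end{proof}

We apply the lemma to two families of detectors.

\smallskip\noindent\emph{Beam detectors.} To a length $\ell$ we attach the widths of a slightly enlarged pencil-beam,
\[
\alpha=J(J\ell)^{1/2s},\qquad w=w(\ell)=J\ell\alpha .
\]
Let $\ell$ be a power of two in $[\ell_1,h/M]$. Then $w\leq\ell/J$ and $J^5\ell\leq h$. For $\bar y$ in a $(w/J)$-net of $\cA$ and $\bar\theta$ in an $\alpha$-net of $\Sp$, we include the detector
\begin{equation}\label{det}
g(x,\theta)=w^{-1}\chi\Big(\frac{x-\bar y}w\Big)\psi(\theta),\qquad\psi=\alpha^{2j_0}\Delta_\theta^{j_0}\Big[\beta\Big(\frac{|\theta-\bar\theta|}\alpha\Big)\Big].
\end{equation}
Here $\chi\in C_c^\infty(B_{1/2})$ is radial with integral one along diameters, $\beta\in C_c^\infty([0,1))$ equals one near zero, and $j_0$ is a large integer fixed after $\ell_1$. We have $|\psi|+\alpha|\nabla\psi|\lesssim1$ and $\int\psi^2\gtrsim\alpha^{d-1}$.

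\smallskip\noindent\emph{Point detectors.} Choose directions $\theta_1,\dots,\theta_{2D}$ in the cap $|\theta+e_d|\leq1/10$, at mutual distances at least $c/D$. By \eqref{int} and the Hahn--Banach theorem, there are detectors $g^y_i$ supported in $\overline{B(y,\ell_0/2)}$, of norm $O(\ell_0^{-C})$, such that
\begin{equation}\label{point}
[v,g_i^y]=v(y,\theta_i)\qquad\text{for every $v\in L^2(Q)$ that is free in }B(y,\ell_0/2).
\end{equation}

These two families satisfy the hypotheses of Lemma \ref{lem:rand} for a fixed $A$, which we take so large that $\tau^{-A}\leq\ell_1/2$. In the rest of this section, $W$ is the resulting coating.

\subsection{Few beams carry a large drop}
In this subsection and the next, we fix $u\in G_W\cV$ with $\|u\|\leq1$. Put
\[
N_\ell(x)=\|u\|_{B(x,w(\ell))},\qquad\Lambda=(\log\tau)^2 .
\]
Let $x,x'\in\cA$ be at distance at least $\ell$ from $\partial\cA$. We call the pair $(x,x')$ \emph{$(a,\ell)$-bad} if
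\[
\ell\leq|x-x'|\leq15\ell,\qquad N_{2\ell}(x)\geq a,\qquad N_\ell(x')\leq e^{-\Lambda}a .
\]

\begin{lemma}\label{lem:bad}
Let $a\geq e^{-5\tau}$, and let $\ell\in[\ell_1,h/M]$ be a power of two. The $(a,\ell)$-bad pairs are covered by $O(DJ^{5d})$ sets of the form $\mathcal T\times\mathcal T$, where $\mathcal T$ is a tube of length $O(\ell)$ and radius $O(w)$.
\end{lemma}
\begin{proof}
Tile $\RR^d$ by cubes of diameter $\ell/10$, and group the bad pairs according to the two cubes that contain their endpoints. Color the groups with $O(J^{5d})$ colors, so that distinct groups of one color are at distance at least $2J^5\ell$. To a pair $(x,x')$ attach the tube $\mathcal T$ of points within $20\ell$ of $x$ and within $C_4w$ of the line through $x$ and $x'$, where $C_4$ is a large constant.

Within one color, select bad pairs $(x_i,x_i')$ one after another, each outside the sets $\mathcal T\times\mathcal T$ of the previous ones. It suffices to show that we cannot select $2D$ pairs. Suppose that we can.

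For each $i$, choose a ball $E_i$ of radius $w/J$, within $O(w)$ of $x_i$, with $\|u\|_{E_i}\gtrsim J^{-d/2}a$. Choose a detector $g_i$ of the form \eqref{det}, with $\bar y_i$ within $w/J$ of $x_i'$, and $\bar\theta_i$ within $\alpha$ of the direction from $x'_i$ to the center of $E_i$. Then
\[
|[u,g_i]|\leq\tau^Ae^{-\Lambda}a .
\]
Each $E_i$ is at distance at least $\ell/2$ from $\partial\cA$ and from all these detectors. We therefore contradict Lemma \ref{lem:rand} if we prove that
\begin{equation}\label{beam}
\sup_\theta|Gg_\bc(x,\theta)|\gtrsim1\qquad\text{for }x\in E_i,\text{ whenever }|c_i|=|\bc|_\infty=1 .
\end{equation}
Let $g^{\rm near}$ be the part of $g_\bc$ that comes from the group of $(x_i,x_i')$, and write $Gg_\bc=G_0g^{\rm near}+v$.

\smallskip\noindent\emph{Estimation of $G_0g^{\rm near}$.} We apply Lemma \ref{lem:bal}, with angle $\alpha/J$, in a ball of radius $20\ell$ that contains the group. Say that a path visits $g_j$ if it meets $B(\bar y_j,w)\times\{|\theta-\bar\theta_j|\leq2\alpha\}$. In that case $x_j$ and $x'_j$ are within $O(w)$ of the initial line of the path. If a path visited two detectors of the group, the later pair would lie in the set $\mathcal T\times\mathcal T$ of the earlier one, for large $C_4$. Each path thus visits at most one detector, and $S\lesssim1$.

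Let $x\in E_i$ and $\theta\in\supp\psi_i$. Every $(\alpha/J)$-path from $(x,\theta)$ visits $g_i$, and stays within $O(w/J)$ of the line through $\bar y_i$ with direction $\theta$. The integral of $g^{\rm near}$ along it is $c_i\psi_i(\theta)+O(1/J)$. Since $\ell(\alpha/J)^{-2s}=1/J$, we obtain
\[
\int G_0g^{\rm near}(x,\theta)\psi_i(\theta)\,d\theta=c_i\int\psi_i^2\,d\theta+o(\alpha^{d-1}).
\]

\smallskip\noindent\emph{Estimation of $v$.} The function $v$ is free in $B(x,H)$ with $H=J^5\ell$, and $\|v\|\lesssim D/w$. Moreover, $\alpha H^{-1/2s}=J^{1-2/s}\leq1/J$. Integration by parts and \eqref{gevt} give
\[
\Big|\int v(x,\theta)\psi_i(\theta)\,d\theta\Big|\lesssim\alpha^{d-1}H^{-C}J^{-2j_0}D/w .
\]
This is $o(\alpha^{d-1})$ when $j_0$ is large in terms of $\kappa$ and the exponent of $\ell_1$. Since $\|\psi_i\|_{L^1}\lesssim\alpha^{d-1}$, \eqref{beam} follows.
\end{proof}

\subsection{Propagation along random chains}
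A random chain of beams rarely uses a bad pair. This gives an inequality of Harnack type, although $u$ may change sign.

\begin{proposition}\label{prop:har}
If $\|u\|_{B_{R_4}}\geq e^{-3\tau}$, then every $x\in\cA$ at distance at least $\ell_0$ from $\partial\cA$ satisfies
\[
\|u\|_{B(x,3\ell_1)}\geq\exp(-\tau^{1-\kappa/2})\|u\|_{B_{R_4}} .
\]
\end{proposition}
\begin{proof}
Let $F_\ell=\max\{\log N_\ell,-5\tau\}$. This function is nonpositive and nondecreasing in $\ell$. If $x,x'\in\cA$ are at distance at least $\ell$ from $\partial\cA$ and $\ell\leq|x-x'|\leq15\ell$, then
\begin{equation}\label{layer}
F_{2\ell}(x)-F_\ell(x')\leq\Lambda+\int_{-5\tau}^0\mathbf 1\{(x,x')\text{ is $(e^t,\ell)$-bad}\}\,dt .
\end{equation}
For a power of two $r\in[2\ell_1,h]$, put $\ell(r)=\max\{r/M,\ell_1\}$. Let $\mathcal F(x,r)$ be the average of $F_{\ell(r)}$ over $B(x,r)$.

\smallskip\noindent\emph{One step.} Let $r'/r\in\{\frac12,1,2\}$ and $r_*=\min\{r,r'\}$. Suppose that $6r_*\leq|x-x'|\leq10r_*$, and that the segment from $x$ to $x'$ lies in $\cA$ at distance at least $3r_*$ from $\partial\cA$. We claim that
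\begin{equation}\label{step}
\mathcal F(x',r')\geq\mathcal F(x,r)-CM\Lambda .
\end{equation}
Put $\ell=\ell(r_*)$ and $n=r_*/\ell\in[2,M]$. Take independent uniform points $X\in B(x,r)$, $X'\in B(x',r')$ and $Z_1,\dots,Z_{n-1}\in B_\ell$. With $Z_0=Z_n=0$, define
\[
X_i=X+\tfrac in(X'-X)+Z_i,\qquad0\leq i\leq n .
\]
Consecutive points satisfy the conditions for \eqref{layer}, and the pair $(X_i,X_{i+1})$ has a density bounded by $Cr_*^{-d}\ell^{-d}$. By Lemma \ref{lem:bad}, the expected number of $(e^t,\ell)$-bad pairs in the chain is at most a constant times
\[
n\,DJ^{5d}(\ell w^{d-1})^2r_*^{-d}\ell^{-d}=DJ^{C_1}\ell^{(d-1)(1+1/s)}r_*^{-(d-1)} .
\]
If $\ell=r_*/M$, this is $O(\tau^{-\kappa})$ by \eqref{kappa}. If $\ell=\ell_1$, it is at most $DJ^{C_1}\ell_1^{(d-1)/s}$, which is $O(\tau^{-\kappa})$ for small $\ell_1$. Summing \eqref{layer} along the chain and taking expectations gives \eqref{step}.

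\smallskip\noindent\emph{Start of the chain.} By \eqref{cut}, there is $x_0$ with $R_4\leq|x_0|\leq R_5$ and $N_{\ell_1}(x_0)\geq\tau^{-C}\|u\|_{B_{R_4}}$. Let $|x_1-x_0|=5\ell_1$, and let $X$ be uniform in $B(x_1,2\ell_1)$. By Lemma \ref{lem:bad}, the pair $(x_0,X)$ is $(e^t,\ell_1)$-bad with probability $O(DJ^{5d}(w(\ell_1)/\ell_1)^{d-1})$. This is at most $1/\tau$ for small $\ell_1$. Hence \eqref{layer} gives
\[
\mathcal F(x_1,2\ell_1)\geq\log\|u\|_{B_{R_4}}-C\Lambda .
\]

\smallskip\noindent\emph{Conclusion.} We can join $(x_1,2\ell_1)$ to $(x,2\ell_1)$ by $O(\log\tau+1/h)=O(\Lambda)$ steps. From each end, move radially towards the middle of $\cA$, doubling the radius at each step until it is about $h/100$. Then connect the two balls with steps of that radius, which is possible because $d\geq2$. By \eqref{step},
\[
\mathcal F(x,2\ell_1)\geq\log\|u\|_{B_{R_4}}-CM\Lambda^2\geq\log\|u\|_{B_{R_4}}-\tau^{1-\kappa/2}.
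\]
The right side exceeds $-5\tau$, so $\log N_{\ell_1}$ is at least this large at some point of $B(x,2\ell_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
First let $u$ be as in Proposition \ref{prop:har}. We verify \eqref{test} for the point detectors. Let $|c_i|=|\bc|_\infty=1$, and set
\[
f_*(x,\theta)=\Phi\big((x-y)/\ell_0\big)\,\psi(\theta).
\]
Here $0\leq\Phi\in C_c^\infty(B(3e_d,1))$ equals one on $B(3e_d,\frac12)$. The bump $0\leq\psi\leq1$ equals one at $\theta_i$, vanishes at the other $\theta_j$, and satisfies $\|\psi\|_{C^1}\lesssim D$. The support of $f_*$ lies in $\cA$ at distance at least $\ell_0$ from $\partial\cA$, and $\|f_*\|_{L^1}\lesssim\ell_0^d$.

Let $\chi$ equal one on $B_R$ and be supported in $B_{R+h/2}$. Then
\[
Gf_*=(1-\chi)G_0f_*+G\big((\theta\cdot\nabla\chi)G_0f_*\big).
\]
By \eqref{L1} and \eqref{int}, the last term is $O(h^{-C}\ell_0^d)$ at $y$. Reciprocity, \eqref{point} and Corollary \ref{cor:bal} now give
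\[
[Gg^y_\bc,f_*]=\sum_jc_jGf_*(y,\theta_j)=c_i\ell_0\,T\Phi(0,\theta_i)+O\big(D^2\ell_0^{1+c}+Dh^{-C}\ell_0^d\big).
\]
Since $T\Phi(0,\theta_i)\gtrsim1$, this has modulus at least $c\ell_0$ for small $\ell_0$. Consequently $\sup_\theta|Gg^y_\bc(x,\theta)|\geq1$ at some $x\in\supp f_*$.

Near this point, $Gg_\bc^y$ has Lipschitz constant $O(D\ell_0^{-C})$. For small $\ell_1$, the supremum therefore stays above $1/2$ on $E=B(x,3\ell_1)$. The function $u$ is free in $B(y,\ell_0/2)$, so Proposition \ref{prop:har}, Lemma \ref{lem:rand} and \eqref{point} yield
\[
\sup_\theta|u(y,\theta)|\geq\exp(-2\tau^{1-\kappa/2})\|u\|_{B_{R_4}} .
\]

Now let $f$ be as in the theorem, with $\|f\|_{\cH'}=1$. Take $\phi$ from Lemma \ref{lem:dim} and apply the last estimate to $u=G_W\phi/C$. The difference $G_Wf-G_W\phi$ is at most $e^{-4\tau}$ in $L^2(B_{R_4}\times\Sp)$, and is $O(\tau^Ce^{-4\tau})$ at $y$ by \eqref{int}. Both errors are absorbed, because $\|G_Wf\|_{B_{R_4}}\geq e^{-2\tau}$.
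\end{proof}

\section{Construction of media with the same albedo operator}\label{sec5}

\subsection{The linearized problem}
We keep the notation of Section \ref{sec4}. A second, much finer, microstructure at $y$ allows a small change of $\sigma$ to imitate any reciprocal perturbation of the interior.

\begin{proposition}\label{prop:ctl}
For each $m$ there is $\tau(m)$ such that, for $\tau\geq\tau(m)$, every $P\in\cM_R$ admits a coating $W$, supported in $\{R_1<|x|<R_9\}$ and with $\|W\|_{C^m}\leq1/\tau$, with the following property. Let $\cB$ be a symmetric bilinear form on $\mathcal X$ such that
\[
|\cB(f,f')|\leq\|G_Wf\|_{B_{R_1}}\|G_Wf'\|_{B_{R_1}} .
\]
Then there is $\tilde\sigma\in C_c^\infty(\{R_1<|x|<R_2\})$ with $\|\tilde\sigma\|_{C^m}\leq e^{\tau/20}$ and
\[
\big|\cB(f,f')-[\tilde\sigma LG_Wf,G_Wf']\big|\leq e^{-\tau}\|f\|_{\cH'}\|f'\|_{\cH'},\qquad f,f'\in\mathcal X .
\]
\end{proposition}
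\begin{proof}
Let $W_0$ be the coating of Theorem \ref{thm:obs}. Put
\[
\Gamma=\exp(3\tau^{1-\kappa/2}),\qquad v_f=G_{W_0}f,\qquad\fn(f)=\|v_f\|_{B_{R_4}} .
\]
Apply Proposition \ref{prop:syn} with $U=\{y\}$, $x_0=y$, $\varrho=\ell_0/20$ and $\eta=\Gamma^{-6}$, and set $W=W_0+p$. Then $\|G_Wf-v_f\|_\cH\lesssim\eta^2\fn(f)$. Define the symmetric forms
\[
\cB_\iota(f,f')=[q_\iota LG_Wf,G_Wf'] .
\]
The function $v_f$ is free in $B(y,8\varrho)$. By \eqref{flat}, \eqref{int} and \eqref{syn},
\begin{equation}\label{forms}
\cB_\iota(f,f')=v_f(y,\theta_{\iota,1})v_{f'}(y,\theta_{\iota,2})+v_f(y,\theta_{\iota,2})v_{f'}(y,\theta_{\iota,1})+O\big(\Gamma^{-3}\fn(f)\fn(f')\big).
\end{equation}

Let $\mathcal X_0$ be the spectral subspace of the quadratic form $\fn^2$ on $\mathcal X$ for the interval $[e^{-4\tau},\infty)$. The map of Lemma \ref{lem:dim} is injective on $\mathcal X_0$, so $\dim\mathcal X_0\leq D$. Theorem \ref{thm:obs} gives $\fn(f)\leq\Gamma\sup|v_f(y,\cdot)|$ for $f\in\mathcal X_0$.

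Let $F$ be a nonzero symmetric tensor in $\mathcal X_0\otimes\mathcal X_0$. After scaling, $F=\sum_ia_if_i\otimes f_i$, where the $f_i$ are orthonormal for $\fn$ and $|a_i|\leq|a_1|=1$. Choose $\theta'$ with $|v_{f_1}(y,\theta')|\geq1/\Gamma$. Then $f=\sum_ia_iv_{f_i}(y,\theta')f_i$ satisfies $\fn(f)\geq1/\Gamma$. Hence there is $\theta$ with
\[
\Big|\sum_ia_iv_{f_i}(y,\theta)v_{f_i}(y,\theta')\Big|\geq\Gamma^{-2}.
\]
By \eqref{int}, \eqref{forms} and the density of $\cI$, we get $\max_\iota|\cB_\iota(F)|\geq\Gamma^{-2}$. On the other hand, $|\cB(F)|\lesssim D$. Thus
\[
|\cB(F)|\lesssim D\Gamma^2\max_\iota|\cB_\iota(F)|
\]
for every symmetric tensor $F$. By the Hahn--Banach theorem, $\cB=\sum t_\iota\cB_\iota$ on $\mathcal X_0\times\mathcal X_0$, with $\sum|t_\iota|\lesssim D\Gamma^2$.

Let $\tilde\sigma=\sum t_\iota q_\iota$. Then $\|\tilde\sigma\|_{C^m}\lesssim D\Gamma^{2+6A_m}=e^{o(\tau)}$. By \eqref{cut}, the form $\cB-\sum t_\iota\cB_\iota$ is bounded by $e^{o(\tau)}\fn(f)\fn(f')$, and it vanishes on $\mathcal X_0\times\mathcal X_0$. We have $\fn(f)\lesssim\|f\|_{\cH'}$ on $\mathcal X$, and $\fn(f)\leq e^{-2\tau}\|f\|_{\cH'}$ on $\mathcal X_0^\perp$. The proposition follows.
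\end{proof}

\subsection{Proof of the main results}
We first record the effect of a common coating on two media.

\begin{lemma}\label{lem:coat}
Let $P,P'\in\cM_R$, and let $\chi\in C_c^\infty(\RR^d)$ equal one on $B_R$. Let the coating $W$ and the sources $f,f'\in\cH'$ vanish near $\supp\chi$. Put $F=(\theta\cdot\nabla\chi)G_Wf$ and $F'=(\theta\cdot\nabla\chi)G'_Wf'$. Then
\begin{align}
[(G'_W-G_W)f,f']&=[(G'-G)F,F'],\label{coat1}\\
\|\mathbf 1_{|x|>R}(G_W'-G_W)f\|_\cH&\lesssim d_R(P,P')\|F\| .\label{coat2}
\end{align}
\end{lemma}
\begin{proof}
The difference $P'-P$ is supported in $\overline{B_R}$. There, $G_Wf=GF$ and $G'_Wf'=G'F'$ by \eqref{cut}. By the resolvent identity and reciprocity, both sides of \eqref{coat1} equal $-[(P'-P)GF,G'F']$.

Let $w=(G'-G)F$. Then $P'w=-(P'-P)G_Wf$, so $(P'+W)(G_Wf+w)=f+Ww$. Hence $(G'_W-G_W)f=w-G'_WWw$, which gives \eqref{coat2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
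\emph{One step.} Let $\tau\geq\tau(m)$ be large, and let $W$ be the coating that Proposition \ref{prop:ctl} attaches to $P$. Suppose that $d_R(P,P')\leq e^{-\tau}$. The form
\[
\cB(f,f')=[(G'_W-G_W)f,f']
\]
is symmetric on $\mathcal X$. Apply Lemma \ref{lem:coat} with $\chi$ supported in $B_{R_1}$ and $|\nabla\chi|\lesssim1/h$. By \eqref{coat2}, applied to $f'$, we have $\|F'\|\lesssim h^{-1}\|G_Wf'\|_{B_{R_1}}$. Then \eqref{coat1} gives
\[
|\cB(f,f')|\lesssim h^{-2}e^{-\tau}\|G_Wf\|_{B_{R_1}}\|G_Wf'\|_{B_{R_1}} .
\]
Proposition \ref{prop:ctl}, applied to a multiple of $\cB$, provides $\tilde\sigma$ with $\|\tilde\sigma\|_{C^m}\leq e^{-0.9\tau}$ such that
\[
\cB(f,f')=[\tilde\sigma LG_Wf,G_Wf']+O(e^{-1.8\tau})
\]
for $f,f'$ in the unit ball of $\mathcal X$. By \eqref{coat2}, we may replace $G_W$ by $G'_W$ on the right without changing the order of the error. On the other hand,
\[
(P'+W+\tilde\sigma L)^{-1}=G'_W-G'_W\tilde\sigma LG'_W+O(e^{-1.8\tau})
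\]
in the norm of $\cH'\to\cH$. The first-order terms cancel, and we obtain
\begin{equation}\label{newton}
d_{R+10h}(P+W,\ P'+W+\tilde\sigma L)\leq e^{-3\tau/2}.
\end{equation}
Both new media belong to $\cM_{R+10h}$.

\smallskip\noindent\emph{Iteration.} For a large $\tau_0$, set
\[
\varepsilon_0=e^{-\tau_0},\qquad\tau_n=(3/2)^n\tau_0,\qquad R^{(0)}=R,\qquad R^{(n+1)}=R^{(n)}+10(\log\tau_n)^{-2}.
\]
The increments have sum $O(1/\log\tau_0)$, so $\lim R^{(n)}<R'$. The thresholds $\tau(m)$ are uniform in the medium and in the radius within $[R,R']$. We can therefore choose integers $m_n\geq m$ with $m_n\to\infty$ and $\tau_n\geq\tau(m_n)$.

Apply the step above successively, with parameters $(R^{(n)},\tau_n,m_n)$. Estimate \eqref{newton} is exactly the hypothesis of the next step. We obtain coatings $W_n$ and functions $\tilde\sigma_n$, supported in $\{R^{(n)}<|x|<R^{(n+1)}\}$, with
\[
\|W_n\|_{C^{m_n}}\leq1/\tau_n,\qquad\|\tilde\sigma_n\|_{C^{m_n}}\leq e^{-0.9\tau_n}.
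\]
Each $W_n$ depends only on $P+\sum_{j<n}W_j$, and hence not on $P'$.

The series $W=\sum W_n$ and $\tilde\sigma=\sum\tilde\sigma_n$ converge in every $C^k$. Their sums have compact support in $\mathcal O$, and $C^m$ norm at most $\delta$ if $\tau_0$ is large. The solution operators converge in norm by the resolvent identity. Passing to the limit in \eqref{newton} gives $d_{R'}(P+W,P'+W+\tilde\sigma L)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $P=P_0$ and $P'=P_0+\sigma_1L+\lambda_1$. For small $\varepsilon$ we have $P'\in\cM_R$ and $d_R(P,P')\leq C\varepsilon\leq\varepsilon_0$. Theorem \ref{thm3} applies, and $(\sigma,\lambda)$ is the medium $P_0+W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\nu$ below the lower bounds of the given coefficients, and fix $R''\in(R,R')$. Let $0\leq\Psi\in C_c^\infty(\{R<|x|<R''\})$ equal one on a smaller annulus. Let $\chi\in C_c^\infty(B_{R''})$ equal one on $B_R$, with $\nabla\chi$ supported in that annulus. Extend both media to $|x|>R$ by $(\sigma_0,\lambda_0+t\Psi)$, where $t\geq1$, and call the results $P,P'\in\cM_{R''}$.

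By \eqref{energy}, $\|Gf\|_{\supp\nabla\chi}\lesssim t^{-1/2}\|f\|_{\cH'}$, and the same holds for $G'$. Identity \eqref{coat1} with $W=0$ uses only that $P=P'$ outside $B_R$. It gives $d_{R''}(P,P')\lesssim1/t$. The number $\varepsilon_0$ of Theorem \ref{thm3}, for the radii $R''<R'$, is the same for all media in $\cM_{R''}$. It therefore suffices to take $t$ large and apply that theorem.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} R. Alonso and W. Sun, \emph{The radiative transfer equation in the forward-peaked regime}, Comm. Math. Phys. 338 (2015).
\bibitem{B} G. Bal, \emph{Inverse transport theory and applications}, Inverse Problems 25 (2009), 053001.
\bibitem{BP1} G. Bal and B. Palacios, \emph{Pencil-beam approximation of stationary Fokker--Planck}, SIAM J. Math. Anal. 52 (2020); arXiv:1910.12150.
\bibitem{BP2} G. Bal and B. Palacios, \emph{Pencil-beam approximation of fractional Fokker--Planck}, arXiv:2012.01906.
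\bibitem{BP3} G. Bal and B. Palacios, \emph{Fermi pencil beams and off-axis laser detection}, arXiv:2109.14023.
\bibitem{CLW} K. Chen, Q. Li and L. Wang, \emph{Stability of inverse transport equation in diffusion scaling and Fokker--Planck limit}, arXiv:1708.03063.
\bibitem{CJLT} L. Chen, Y. Jiang, H. Liu and L. Tao, \emph{Revisiting the borderline between visibility and invisibility in the Calder\'on problem}, arXiv:2612.17170.
\bibitem{CS} M. Choulli and P. Stefanov, \emph{An inverse boundary value problem for the stationary transport equation}, Osaka J. Math. 36 (1999).
\bibitem{DEHKN} T. Daud\'e, A. Enciso, B. Helffer, N. Kamran and F. Nicoleau, \emph{A sharp regularity threshold for uniqueness in Riemannian Calder\'on-type problems}, arXiv:2605.21705.
\bibitem{DHKN} T. Daud\'e, B. Helffer, N. Kamran and F. Nicoleau, \emph{Global counterexamples to uniqueness for a Calder\'on problem with $C^k$ conductivities}, arXiv:2406.14063.
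\bibitem{GPR} C. Gomez, O. Pinaud and L. Ryzhik, \emph{Hypoelliptic estimates in radiative transfer}, Comm. Partial Differential Equations 41 (2016).
\bibitem{GLU} A. Greenleaf, M. Lassas and G. Uhlmann, \emph{On nonuniqueness for Calder\'on's inverse problem}, Math. Res. Lett. 10 (2003).
\bibitem{KRS} H. Koch, A. R\"uland and M. Salo, \emph{On instability mechanisms for inverse problems}, Ars Inveniendi Analytica (2021), Paper No. 7.
\bibitem{KOVW} R. V. Kohn, D. Onofrei, M. S. Vogelius and M. I. Weinstein, \emph{Cloaking via change of variables for the Helmholtz equation}, Comm. Pure Appl. Math. 63 (2010).
\bibitem{Ma} N. Mandache, \emph{Exponential instability in an inverse problem for the Schr\"odinger equation}, Inverse Problems 17 (2001).
\bibitem{Mk} V. A. Markel, \emph{Modified spherical harmonics method for solving the radiative transport equation}, Waves Random Media 14 (2004).
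\bibitem{Mo} J. Moser, \emph{A rapidly convergent iteration method and non-linear partial differential equations I, II}, Ann. Scuola Norm. Sup. Pisa 20 (1966).
\bibitem{OAI} OpenAI, \emph{Nonuniqueness for bounded measurable scalar conductivities in three dimensions}, preprint (2026), \texttt{github.com/openai/math}.
\bibitem{RV} M. Rudelson and R. Vershynin, \emph{Smallest singular value of a random rectangular matrix}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{SU} J. Sylvester and G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. 125 (1987).
\end{thebibliography}
\end{document}
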